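# Airy$_\beta$ edge limit for $\beta$-additions and $\beta$-corners of general spectra

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove edge universality, for every $\beta>0$, for the $N$-particle systems obtained from deterministic spectra by taking corners and $\beta$-additions. At a regular edge, the joint moments of power sums of degree $\asymp N^{2/3}$ converge to the Laplace transforms of the Airy$_\beta$ process. In particular, the largest particle on a macroscopic level of the $\beta$-corners process with a general top row has Tracy–Widom$_\beta$ fluctuations. The proof extracts moments by Dunkl operators. Its main input is an estimate on the logarithm of the multivariate Bessel function that is uniform up to degree $N^{2/3}$.

## 1. Introduction

### 1.1 Overview

Two basic operations on invariant random matrices are adding independent matrices and passing to a principal submatrix. On the level of spectra, both make sense for every $\beta=2\theta>0$ [GM20, BCG22]. Addition multiplies Bessel generating functions (BGFs), and taking a corner sets some of their variables to zero. The global behavior of the resulting systems is now understood: Cuenca and Xu [CX25] characterized the law of large numbers, and Xu [Xu26] characterized the central limit theorem, through the coefficients of the logarithmic BGF.

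We study the largest particles, which are expected to converge to the Airy$_\beta$ process of Ramírez, Rider and Virág [RRV11]. For general spectra this is known in the classical cases. Ahn [Ahn22] treated sums and corners at $\beta=2$, and Ji and Park [JP21] treated $A+UBU^*$ with $U$ unitary or orthogonal.

For general $\beta$, the closest result is that of Keating and Xu [KX24], on $\beta$-additions of Gaussian and Laguerre ensembles. Gorin, Xu and Zhang [GXZ24] treated the Gaussian corners process and Dyson Brownian motion. In both works the BGF is an explicit product over the variables and the free cumulants are nonnegative. Dynamical methods cover Dyson Brownian motion from general initial data for $\beta\ge1$ [AH20], and the Laguerre and Jacobi processes [HZ24].

To our knowledge, sums and corners of general spectra at general $\beta$ have remained open. There are three obstacles. The logarithmic BGF is not explicit and contains products of arbitrarily many power sums. The free cumulants have both signs, and their generating series need not converge at the point that governs the edge. Finally, $\beta$-addition is not known to preserve positivity, so probabilistic a priori bounds are unavailable. This paper settles the problem at regular edges.

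### 1.2 Main results

For a probability measure $\mu$ on $[0,L]$, let $G_\mu$ be its Cauchy transform, and let $R_\mu(w)=G_\mu^{-1}(w)-1/w$ for $0<w<G_\mu(L+)$.

Fix $\theta>0$ and $m\ge0$. For each $N$, take tuples $a^{(s)}\in[0,\infty)^{N_s}$ with $N_s\ge N$, for $1\le s\le m$. Take also the $R$-transform $R_0^N$ of a compactly supported probability measure on $[0,\infty)$ with nonnegative free cumulants. With $B_a$ the multivariate Bessel function, put
$$
\mathcal G(x)=\exp\Big(N\theta\sum_{i=1}^N\int_0^{x_i}R^N_0(w)\,dw\Big)\prod_{s=1}^m B_{a^{(s)}}(N\theta x_1,\dots,N\theta x_N,0^{N_s-N};\theta).\tag{1.1}
$$
The $s$-th Bessel factor is the rescaled BGF of level $N$ of the $\beta$-corners process with top row $a^{(s)}$ [Cue21]. The first factor is optional, since $R_0^N=0$ is allowed. It covers the shifted Gaussian ensemble, $R_0^N=2\sigma+\sigma^2w$, as well as Laguerre ensembles and sums of these.

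The particles $c=(c_1,\dots,c_N)$ are described by their moment functional on symmetric polynomials,
$$
\mathbb E[F(c)]:=F(D_1,\dots,D_N)\,\mathcal G\,\big|_{x=0},
$$
where $D_i$ are the normalized Dunkl operators of Section 2.1. If $\mathcal G(x/N\theta)$ is the BGF of a probability measure, then $\mathbb E$ is the expectation under that measure [BCG22].

**Definition 1.1 (Regular edge).** Suppose that, as $N\to\infty$:

- $\rho_s^N:=N/N_s\to\rho_s\in(0,1]$;
- the empirical measure $\mu_s^N$ of $a^{(s)}$ converges weakly to $\mu_s$, and $\limsup\max_i a_i^{(s)}\le L_s<\infty$;
- $R_0^N\to R_0$ locally uniformly on a disc $|w|<w_0\le\infty$.

We say that the system has a *regular edge* if
$$
K(w)=\frac1w+R_0(w)+\sum_{s=1}^mR_{\mu_s}(\rho_sw)
$$
has a critical point $w_\infty$ with $0<w_\infty<w_0$ and $\rho_sw_\infty<G_{\mu_s}(L_s+)$ for all $s$.

Define $K_N$ in the same way from $R_0^N,\mu_s^N,\rho_s^N$. By Section 2.3, $K''(w_\infty)>0$, and for large $N$ the function $K_N$ has a critical point $w_N\to w_\infty$. Set
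$$
\mathfrak e_N=K_N(w_N),\qquad \mathfrak s_N=\big(K_N''(w_N)/2\big)^{1/3},\qquad \ell_N=\mathfrak e_NN^{2/3}/\mathfrak s_N .
$$
Let $\mathfrak a_1>\mathfrak a_2>\cdots$ be the Airy$_\beta$ process. Thus the $-\mathfrak a_j$ are the eigenvalues of $-\frac{d^2}{dx^2}+x+\frac2{\sqrt\beta}W'$ on the half-line, where $W'$ is white noise.

**Theorem 1.2 (Edge limit in moments).** *Let $\beta>0$ and assume a regular edge. If $k_i=k_i(N)$ are integers with $k_i/\ell_N\to t_i>0$ for $1\le i\le p$, then*
$$
\lim_{N\to\infty}\mathbb E\prod_{i=1}^p\sum_{j=1}^N\Big(\frac{c_j}{\mathfrak e_N}\Big)^{k_i}=\mathbf E\prod_{i=1}^p\sum_{j\ge1}e^{t_i\mathfrak a_j}.
$$

**Theorem 1.3 (Edge limit in distribution).** *Assume in addition that $\mathbb E$ is given by a probability measure on tuples $c_1\ge\dots\ge c_N$. Then for every $J$,*
$$
\big(N^{2/3}(c_j-\mathfrak e_N)/\mathfrak s_N\big)_{j\le J}\Longrightarrow(\mathfrak a_j)_{j\le J}.
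$$

**Remark 1.4.** We do not prove that $\beta$-addition preserves positivity. For $m\ge2$ and $\beta\notin\{1,2,4\}$, the unconditional statement is Theorem 1.2, which is the form of convergence used in [KX24]. In Theorem 1.3, nonnegativity of the spectra is only a normalization, since they can be translated.

### 1.3 Applications

First, take $m=1$, $R_0^N=0$ and $\rho_1<1$. This is a level of the $\beta$-corners process, which is a probability measure for every $\beta>0$. By (2.3) below, the edge is regular exactly when
$$
\lim_{z\downarrow L_1}\frac{-G_{\mu_1}'(z)}{G_{\mu_1}(z)^2}>\frac1{1-\rho_1}.\tag{1.2}
$$
Under (1.2), the largest particle has Tracy–Widom$_\beta$ fluctuations. No rate of convergence or local regularity is required of the top row.

Second, suppose that each $\mu_s$ has no atom at $L_s$ and satisfies $\int(L_s-y)^{-2}\mu_s(dy)=\infty$. This includes densities of order $(L_s-y)^\tau$ with $-1<\tau\le1$. By Cauchy–Schwarz, the limit in (1.2) is then infinite for each $\mu_s$. Hence, by (2.3), every macroscopic corner and every $\beta$-addition of two or more such spectra has a regular edge.

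Third, Theorem 1.3 applies to sums of compressed orthogonally, unitarily or symplectically invariant matrices. With $m=1$ and a Gaussian factor, it applies to Dyson Brownian motion at a fixed time, including $\beta<1$.

### 1.4 Methodology

The starting point is the method of [Xu26]. There, Dunkl operators act on the exponential of the logarithmic BGF, and the topological expansion of $\log B_a$ shows that each additional power sum costs a factor $N^{-1}$. That argument is carried out in fixed degree. We make both of its ingredients uniform up to degree $N^{2/3}$, where all genera contribute.

Section 3 gives a uniform counterpart of the bound in [Xu26, Lemma 5.1]. We derive a closed equation for $\partial_1\log B_a$ and solve it in a variable that straightens the Cauchy transform. This reaches beyond the disc of convergence of the $R$-transform. The equation is a relative of the decomposition equations of Chapuy and Dołęga [CD22], and the operator in it is the Lax operator of Nazarov and Sklyanin [NS13].

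Section 4 treats the Dunkl action. We resum the leading Lukasiewicz paths exactly, so their signs never have to be estimated. What remains is a contraction, and its main part depends on the model only through $\ell_N$. Perturbative solutions of Schwinger–Dyson equations are classical, see [CGM09]. The new point is a norm in which the contraction persists at the edge scale.

Section 5 identifies the limit by comparing high moments with those of the Gaussian ensemble, in the spirit of [Sos99].

**Notation.** We write $b=\theta^{-1}-1$. Constants $C$ do not depend on $N$, which is always taken large. In coefficient bounds, $O(j^{-q})$ means $O((1+j)^{-q})$.

## 2. Preliminaries

### 2.1 Dunkl operators

In $n$ variables, let
$$
D_i=\frac1{n\theta}\Big(\partial_i+\theta\sum_{j\ne i}\frac{1-\sigma_{ij}}{x_i-x_j}\Big),
$$
where $\sigma_{ij}$ exchanges $x_i$ and $x_j$. These operators commute. The pairing $\langle f,g\rangle=f(D_1,\dots,D_n)g|_{x=0}$ is graded, symmetric and $S_n$-invariant [Dun91].

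Write $x=x_1$, $D=D_1$ and $\tau_k=\frac1n\sum_ix_i^k$. In degrees below $n$, the polynomials symmetric in $x_2,\dots,x_n$ are freely generated by $x,\tau_1,\tau_2,\dots$. Let $\operatorname{tr}$ denote the average over $S_n$. For symmetric $F$ we have $\operatorname{tr}(x^kF)=\tau_kF$, and a direct computation gives
$$
D(x^kF)=\sum_{j=0}^{k-1}\tau_jx^{k-1-j}F+\frac{bk}{n}x^{k-1}F+\frac1{\theta n^2}\sum_{l\ge1}l\,x^{k+l-1}\partial_{\tau_l}F.\tag{2.1}
$$

### 2.2 Multivariate Bessel functions

Let $a\in[0,L]^n$ have empirical measure $\mu$, with moments $\mathsf m_k$. The function $B(x)=B_a(n\theta x;\theta)$ is entire and symmetric, with $B(0)=1$, and it satisfies [Opd93]
$$
\operatorname{tr}D^kB=\mathsf m_kB,\qquad k\ge0.\tag{2.2}
$$
We attach to $\mu$ the functions
$$
M(\zeta)=\int\frac{\mu(dy)}{1-y\zeta},\qquad g(\zeta)=\zeta M(\zeta)=G_\mu(1/\zeta),\qquad \eta(\zeta)=\frac1\zeta-\frac1{g(\zeta)}.
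$$
Then $R_\mu(g(\zeta))=\eta(\zeta)$. The Nevanlinna representation of $1/G_\mu$ gives $\eta(\zeta)=\mathsf m_1+\int\frac{\zeta\,\nu(dy)}{1-y\zeta}$, with $\nu$ a positive measure on $[0,L]$. So $\eta$ has nonnegative Taylor coefficients. Put
$$
h=1+\zeta^2\eta'=g'/M^2.
$$

**Lemma 2.1.** *Let $r<1/L$. On $|\zeta|,|\tilde\zeta|\le r$, the functions $M(\zeta)$ and $g[\zeta,\tilde\zeta]=\frac{g(\zeta)-g(\tilde\zeta)}{\zeta-\tilde\zeta}$ are bounded and bounded away from zero, uniformly in $\mu$. In particular, $g$ is univalent on $|\zeta|<1/L$.*

*Proof.* We have $\operatorname{Re}M>0$ and $g[\zeta,\tilde\zeta]=\int\frac{\mu(dy)}{(1-y\zeta)(1-y\tilde\zeta)}$. As $y$ ranges over $[0,L]$, the argument of each factor stays in an interval of length less than $\pi/2$. Hence the integrand stays in an open half-plane, and the integral is nonzero. Uniformity follows from weak compactness. ∎

### 2.3 The limit shape

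Let $g_s,\eta_s,h_s$ be the functions attached to $\mu_s$, and let $\zeta_s(w)=g_s^{-1}(\rho_sw)$. Differentiating $K$ gives
$$
w^2K'(w)=-1+w^2R_0'(w)+\sum_{s=1}^m\frac1{\rho_s}\Big(1-\frac1{h_s(\zeta_s(w))}\Big).\tag{2.3}
$$
For $w>0$, the right side is either identically $-1$ or has strictly positive derivative. So the critical point is unique and $K''(w_\infty)>0$. Since $K_N\to K$ on a complex neighborhood of $w_\infty$, we get $w_N\to w_\infty$, and $\mathfrak e_N,\mathfrak s_N$ have positive limits.

From now on we rescale the data so that $\mathfrak e_N=1$. We also enlarge each $L_s$ slightly so that $a^{(s)}\in[0,L_s]^{N_s}$. All objects now refer to finite $N$, and we drop the index. Write $K=1/w+R$ and $w_*=w_N$, and put
$$
\chi=\big(2/K''(w_*)\big)^{1/2},\qquad y(u)=-\chi\,(1-1/u)^{1/2},\qquad z(u)=\frac1{2\chi}(1-1/u)^{-1/2}.
$$
Note that $N\chi=\ell^{3/2}$. For a series $f$ in $1/u$, let $f_j$ be the coefficient of $u^{-j}$.

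**Lemma 2.2.** *The function $R$ is the $R$-transform of a probability measure on $[0,1]$. Let $G(u)=\sum_km_ku^{-k-1}$ be its Cauchy transform, and let $\Omega_0=G(\{|u|\ge1\}\cup\{\infty\})$. There are numbers $r_s<1/L_s$, an open set $\Omega\supset\Omega_0$ and a cycle $\Gamma\subset\Omega$, all independent of $N$, with the following properties.*

*(a) The functions $R$ and $\zeta_s$ are holomorphic and uniformly bounded on $\Omega$, with $|\zeta_s|\le r_s$. The cycle $\Gamma$ is null-homologous in $\Omega$, winds once around $\Omega_0$, and stays at distance at least $1/C$ from $\Omega_0$.*

*(b) Let $\Psi$ be holomorphic and bounded on a fixed neighborhood of the limit of the sets $\Omega_0$. With constants depending on $\Psi$ only through its bound,*
$$
(\Psi(G))_j=O(j^{-3/2}),\qquad \Big(-\Psi(G)\frac{G'}G\Big)_j=\frac{\chi^2\Psi(w_*)}{w_*}\,z_j+O(j^{-3/2}).
$$
*If $\Psi(0)=0$, then also $(u\Psi(G))_j=\Psi'(w_*)\,y_j+O(j^{-5/2})$.*

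*Proof.* The function $R_\mu(\rho w)$ is the $R$-transform of the compression of $\mu$ by a free projection of trace $\rho$ [NS06, Lecture 14]. So $R$ belongs to a free sum of nonnegative operators. Its Cauchy transform continues along $(1,\infty)$ as the inverse of $K|_{(0,w_*)}$. By Pringsheim's theorem, the measure is supported in $[0,1]$.

Near $u=1$, the function $G$ is holomorphic in $\sqrt{1-1/u}$, and $G=w_*+y(u)+O(|u-1|)$. This holds on a neighborhood independent of $N$, because $K_N$ converges near $w_\infty$. Away from $[0,1]$, the function $G$ is holomorphic and nonzero. It follows that $G$ converges uniformly on $|u|\ge1$ as $N\to\infty$.

Put $\omega_s(u)=\zeta_s(G(u))$. The relations $K(G)=u$ and $1/\omega_s=1/(\rho_sG)+\eta_s(\omega_s)$ give
$$
\omega_s=\frac{\rho_s}{u-R_0(G)-(1-\rho_s)\eta_s(\omega_s)-\sum_{s'\ne s}\eta_{s'}(\omega_{s'})}.
$$
By induction on the order, each $\omega_s$ has nonnegative coefficients in $1/u$. It continues along $(1,\infty)$, so Pringsheim's theorem gives $|\omega_s(u)|\le\zeta_s(w_*)$ for $|u|\ge1$. Also $|G(u)|\le w_*$ there.

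By regularity, we can fix $r_s$ with $\lim\zeta_s(w_*)<r_s<1/L_s$. The limit of $\Omega_0$ is then a compact subset of the limit of the open sets $\{|w|<w_0\}\cap\bigcap_s\rho_s^{-1}g_s(\{|\zeta|<r_s\})$. Take for $\Omega$ a relatively compact neighborhood of it inside that open set, and choose $\Gamma$ accordingly. This proves (a).

The functions in (b) are holomorphic on a fixed domain $\{|u|>1-\epsilon_0\}\setminus[0,1]$, including at infinity. Near $u=1$ they have convergent expansions in powers of $\sqrt{1-1/u}$. The transfer theorem [FO90] states that a term $O(|1-1/u|^q)$ on such a domain has coefficients $O(j^{-q-1})$. Applying it after subtracting the leading terms proves (b). ∎

## 3. The logarithm of the Bessel function in growing degree

Fix $A>0$, and set
$$
d=\lfloor A\ell\rfloor\asymp N^{2/3},\qquad \kappa=N^{-5/6}.
$$
Constants may now depend on $A$.

In this section $n\asymp N$, and $a$, $B$ are as in Section 2.2. We work with power series symmetric in $x_2,\dots,x_n$, modulo terms of degree greater than $d$. Put $\zeta=g^{-1}(x)$ and $Q_k=\operatorname{tr}\zeta^k$ for $k\ge1$. The monomials $\zeta^kQ_{k_1}\cdots Q_{k_p}$ with $k+\sum k_i\le d$ form a basis. For a fixed $r<1/L$, use the $\ell^1$ norm with weights
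$$
\|\zeta^kQ_{k_1}\cdots Q_{k_p}\|=r^{k+k_1+\dots+k_p}\kappa^p .
$$
This norm is submultiplicative.

**Proposition 3.1.** *Uniformly in $a\in[0,L]^n$,*
$$
\frac1{n\theta}\,\partial_1\log B=R_\mu(x)+U,\qquad \|U\|\le C\kappa .
$$

*Proof.* Fix $r<r''<r'<1/L$. By Cauchy's estimates, a function bounded and holomorphic on the disc of radius $r'$ has bounded norm, and the same holds in two variables. By Lemma 2.1, this applies to $M^{\pm1}$, $1/g'$, $1/h$ and $1/g[\cdot,\cdot]$.

**Step 1. A small operator.** Let $\mathsf L=xD+\operatorname{tr}-1$, which preserves degree. Rewriting (2.1) in the variable $\zeta$ gives, for symmetric $F$,
$$
\mathsf L(\zeta^kF)=F\;\widetilde{\operatorname{tr}}\Big[\frac{M(\tilde\zeta)}{g[\zeta,\tilde\zeta]}\sum_{j=1}^k\zeta^{k-j}\tilde\zeta^{j}\Big]+\frac{M(\zeta)}{g'(\zeta)}\Big(\frac{bk}n\zeta^kF+\frac1{\theta n^2}\sum_ll\,\zeta^{k+l}\partial_{Q_l}F\Big).
$$
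Here $\widetilde{\operatorname{tr}}$ replaces $\tilde\zeta^j$ by $Q_j$, and only $j\ge1$ occurs. On a monomial, the three terms multiply the norm by at most $C\kappa k$, $Ck/n$ and $Cd/(n^2\kappa)$, respectively. The last term is absent when $F=1$. Therefore
$$
\|\mathsf L\|\le CN^{-1/6},\qquad \|\mathsf L\zeta^k\|\le C\kappa\,k\,r^k.\tag{3.1}
$$
In particular, $1+\mathsf L$ is invertible.

**Step 2. A closed equation.** By (2.2),
$$
(1+\mathsf L)D^kB=xD^{k+1}B+\mathsf m_kB.
$$
This identity is exact, and we now reduce it modulo degrees above $d$. Put $Y=(1+\mathsf L)^{-1}x$ and $\hat B=(1+\mathsf L)^{-1}B$. The operator $Y$ raises degree, so iteration gives $D^kB=\sum_{j\ge0}\mathsf m_{k+j}Y^j\hat B$. The cases $k=0$ and $k=1$, together with $\eta=(M-1)/(\zeta M)$, yield
$$
DB=\eta(Y)B.
$$

Let $\mathcal R=(n\theta)^{-1}\partial_1\log B=\eta(\zeta)+U$. Since $B$ is symmetric, conjugation by $B$ fixes $\operatorname{tr}$ and sends $D$ to $D+\mathcal R$. Using $x=\zeta M$ and $1+x\eta=M$, we obtain
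$$
\eta(\zeta)+U=\eta(Y_U)\,1,\qquad\text{where}\quad Y_V=(1+\Delta_V)^{-1}\zeta,\quad \Delta_V=M^{-1}\mathsf L+\zeta V.\tag{3.2}
$$

**Step 3. Solving the equation.** Let $\|V\|$ be small. Then $\|Y_V\|\le r''$ and $\|Y_V-\zeta\|\le C\|\Delta_V\|$. Telescoping gives
$$
Y_V^k1-\zeta^k=-\sum_{j=1}^{k}Y_V^{k-j}(1+\Delta_V)^{-1}\Delta_V\zeta^{j}.
$$
By (3.1), $\Delta_V\zeta^j=\zeta^{j+1}V+O(\kappa jr^j)$. It follows that
$$
\|Y_V^k1-\zeta^k+k\zeta^{k+1}V\|\le Ck^2(r'')^k\big(\kappa+\|\Delta_V\|\,\|V\|\big).
$$
The Taylor coefficients of $\eta$ are $O((r')^{-k})$. Hence $\mathcal E(V):=\eta(Y_V)1-\eta(\zeta)+\zeta^2\eta'(\zeta)V$ satisfies
$$
\|h^{-1}\mathcal E(V)\|\le C_1\big(\kappa+(N^{-1/6}+\|V\|)\|V\|\big).
$$

Equation (3.2) reads $U=h^{-1}\mathcal E(U)$. The terms of degree at most $j$ on the right depend only on the terms of $U$ of degree less than $j$. Truncation does not increase the norm. By induction on $j$, every truncation of $U$ therefore has norm at most $2C_1\kappa$. ∎

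## 4. Action of Dunkl operators

### 4.1 An exact recursion

We now take $n=N$ and let the Dunkl operators act on the particle variables, with $c=c_1$ in the role of $x$. Put $\xi_k=\tau_k-m_k$. Let $\mathcal V$ be the span of the monomials $c^k\xi_{k_1}\cdots\xi_{k_p}$ with $k_i\ge1$ and degree $k+\sum k_i\le d$. Let $\mathcal P\subset\mathcal V$ be the span of those with $k=0$. The projection $\pi:\mathcal V\to\mathcal P$ sets $c=0$.

For a series $f$ in $1/u$, define $T_f(c^kF)=\sum_{j\le k}f_jc^{k-j}F$ for $F\in\mathcal P$. Then $T_fT_g=T_{fg}$. With $\xi(u)=\sum_k\xi_ku^{-k-1}$, formula (2.1) becomes
$$
D=T_G+\delta,\qquad \delta=T_\xi+\delta',\qquad \delta'=\frac bN\partial_c+\frac1{\theta N^2}\sum_ll\,c^{l-1}\partial_{\xi_l}.
$$
Similarly, $\operatorname{tr}=\operatorname{tr}_0+\operatorname{tr}_1$, where $\operatorname{tr}_0=\pi T_{uG}$ sends $c^k$ to $m_k$, and $\operatorname{tr}_1=\pi T_{u\xi}$ sends $c^k$ to $\xi_k$. In particular,
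$$
\operatorname{tr}_0T_fT_\xi=\operatorname{tr}_1T_{Gf}.\tag{4.1}
$$

Let $\mathcal R=(N\theta)^{-1}\partial_1\log\mathcal G$. By (1.1) and Proposition 3.1 with $r=r_s$, we have $\mathcal R=R(x)+\sum_sU_s$ up to degree $d$. In $U_s$, the variable $\zeta$ is replaced by $\zeta_s(x)$, and $Q_k$ by $\rho_s\operatorname{tr}\zeta_s(x)^k$.

To a term $f_0(x)\prod_{i\ge1}\operatorname{tr}f_i(x)$ of $\mathcal R$, attach the operator
$$
(\operatorname{tr}f_1(D))\cdots(\operatorname{tr}f_p(D))\operatorname{tr}f_0(D):\ \mathcal V\to\mathcal P.
$$
Here $D$ is nilpotent on $\mathcal V$, and $f(D)$ is defined by the Taylor series at $0$. Let $\mathcal A$ be the sum of these operators over all terms, and put
$$
\mathcal N=\mathcal A-\operatorname{tr}T_{R(G)}-\operatorname{tr}_1T_{GR'(G)}.
$$

**Lemma 4.1.** *For all $\phi\in\mathcal V$, we have $\mathbb E[\operatorname{tr}_1\phi]=\mathbb E[\mathcal N\,T_{-G'/G}\,\phi]$.*

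*Proof.* We have $\langle\phi,\mathcal G\rangle=\mathbb E[\operatorname{tr}\phi]$ and $D\mathcal G=\mathcal R\mathcal G$. The symmetry of the pairing gives
$$
\langle c\phi,\mathcal G\rangle=\langle\phi,\mathcal R\mathcal G\rangle=\langle\mathcal R(D_1,\dots,D_N)\phi,\mathcal G\rangle.
$$
The operator $\frac1N\sum_jf(D_j)$ commutes with symmetrization, and on symmetric polynomials it equals $\operatorname{tr}f(D)$. Thus $\mathbb E[\operatorname{tr}(c\phi)]=\mathbb E[\mathcal A\phi]$.

Apply this to $T_{1/u}\psi$, using $cT_{1/u}\psi=\psi-\pi\psi$. Since $GR(G)=uG-1$, we have $\operatorname{tr}_0-\pi=\operatorname{tr}_0T_{R(G)/u}$, and these terms cancel. Moreover,
$$
u-R(G)-GR'(G)=-GK'(G)=-G/G'.
$$
What remains is $\mathbb E[\operatorname{tr}_1T_{-G/(uG')}\psi]=\mathbb E[\mathcal NT_{1/u}\psi]$. Now take $\psi=T_{-uG'/G}\,\phi$. ∎

### 4.2 A norm at the edge scale

Let $v_k=(1+k)^{-7/8}$ and $\varepsilon=d^{7/8}/N$. Let $\Lambda\ge1$ be a constant to be chosen. Give $\mathcal V$ the $\ell^1$ norm with weights
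$$
\|c^k\xi_{k_1}\cdots\xi_{k_p}\|=e^{\Lambda(k+k_1+\dots+k_p)/d}\;v_k\prod_{i=1}^p(\varepsilon v_{k_i}).
$$
In terms of $d$, we have $N^{-1}\asymp d^{-3/2}$, $\varepsilon\asymp d^{-5/8}$ and $\kappa\asymp d^{-5/4}$. The constants in the rest of this section do not depend on $\Lambda$.

**Lemma 4.2.**

*(a) $\|\operatorname{tr}_0\|\le C$, $\ \|\operatorname{tr}_1\|\le\varepsilon$, $\ \|\delta\|\le Cd^{-1/2}$, and $\|D|_{\mathcal P}\|\le Cd^{-11/8}$.*

*(b) If $f_j=O(j^{-3/2})$, then $\|T_f\|\le C$, $\ \|[\delta,T_f]\|\le Cd^{-1}$, and $\|\pi T_f\delta'\|\le Cd^{-9/8}$.*

*(c) If $f_j=O(j^{-5/2})$, then $\|\pi T_f\delta'\|\le Cd^{-11/8}$.*

*(d) If $f_j=O(j^{-1/2})$, then $\|T_f\|\le C(d/\Lambda)^{1/2}$.*

*Proof.* It suffices to test each operator on a monomial $c^k\xi_{k_1}\cdots\xi_{k_p}$. No operator raises the degree, so we may ignore the exponential weight except in (d). Convolutions are estimated by splitting them at the midpoint and using $\sum_{j\le k}v_j\le C(1+k)v_k$.

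Call the two parts of $\delta'$ the *derivative term* and the *joining term*. Suppose that an operator built from the joining term replaces $c^k\xi_l$ by $\frac l{\theta N^2}P_{k,l}(c)$. Since $\sum k_i\le d$, its norm is at most
$$
\frac{Cd}{N^2\varepsilon}\max_{k,l}\frac{\|P_{k,l}\|}{v_kv_l}\le Cd^{-11/8}\max_{k,l}\frac{\|P_{k,l}\|}{v_kv_l}.\tag{4.2}
$$

(a) The bound on $\operatorname{tr}_0$ follows from $m_k=O(k^{-3/2})$, and the bound on $\operatorname{tr}_1$ from the definition of the norm. The operator $T_\xi$ costs $\varepsilon\sum_jv_jv_{k-1-j}/v_k\le C\varepsilon d^{1/8}$. The derivative term costs $Cd/N$. For the joining term, $P_{k,l}=c^{k+l-1}$, and the maximum in (4.2) is $O(d^{7/8})$. All three costs are $O(d^{-1/2})$. On $\mathcal P$, only the joining term acts, with $k=0$, and the maximum is $O(1)$.

(b), (c) The bound on $T_f$ is $\sum_j|f_j|v_{k-j}\le Cv_k$. Next, $T_f$ commutes with $T_\xi$, and
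$$
[\partial_c,T_f]\,c^k=-\sum_{j<k}jf_jc^{k-1-j}.
$$
So the derivative term contributes $Cd^{1/2}/N\le Cd^{-1}$ to the commutator. For the joining term,
$$
P_{k,l}=-\sum_{k<j<k+l}f_jc^{k+l-1-j},\qquad \|P_{k,l}\|\le C(1+k)^{-1/2}v_{k+l}.
$$
The maximum in (4.2) is $O(d^{3/8})$, which again gives $Cd^{-1}$.

In $\pi T_f\delta'$, the derivative term costs $Ck|f_{k-1}|/(Nv_k)$, and the joining term has $P_{k,l}=f_{k+l-1}$. In case (b), these give $Cd^{3/8}/N$ and $Cd^{-11/8}d^{1/4}$, and both are $O(d^{-9/8})$. In case (c), they give $C/N$ and $Cd^{-11/8}$.

(d) We must bound $\sum_{j\le k}(1+j)^{-1/2}e^{-\Lambda j/d}v_{k-j}/v_k$. The range $j\le k/2$ gives $C(d/\Lambda)^{1/2}$. The range $j>k/2$ gives $Ck^{1/2}e^{-\Lambda k/2d}$, which is also at most $C(d/\Lambda)^{1/2}$. ∎

### 4.3 Reduction to the leading terms

**Proposition 4.3.** *Let $\mathcal M=(\pi T_y\delta'+\operatorname{tr}_1\delta)\,T_z$. Then*
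$$
\|\mathcal M\|\le C\varepsilon\Lambda^{-1/2},\qquad \|\mathcal NT_{-G'/G}-\mathcal M\|\le C\varepsilon\, d^{-1/8}.
$$

*Proof.* The first bound follows from Lemma 4.2, because $d^{-9/8}\asymp\varepsilon d^{-1/2}$. For the second, write $\approx$ for equality up to an operator of norm $O(d^{-5/4})$.

**Step 1. Removing the terms $U_s$.** For $w\in\Gamma$, let $\mathsf r=(w-G)^{-1}$ and $T=T_{\mathsf r}=(w-T_G)^{-1}$. By Lemmas 2.2 and 4.2, $\|T\|\le C$, and
$$
(w-D)^{-1}=T+T\delta T+T\delta T\delta T+O(d^{-3/2}).\tag{4.3}
$$
For $f$ holomorphic on $\Omega$, we have $f(D)=\frac1{2\pi i}\oint_\Gamma f(w)(w-D)^{-1}dw$. Hence $\|f(D)\|\le C\sup_\Gamma|f|$, and in particular $\|\zeta_s(D)^k\|\le Cr_s^k$.

For $k\ge1$, we can factor one $D$ out of $\zeta_s(D)^k$. Lemma 4.2(a) then gives
$$
\big\|\operatorname{tr}\zeta_s(D)^k|_{\mathcal P}\big\|\le Cr_s^kd^{-11/8}\le\kappa r_s^k .
$$
So each monomial of $U_s$ gives an operator whose norm is at most $C$ times the weight of that monomial in Section 3. By Proposition 3.1, $\mathcal A\approx\operatorname{tr}R(D)$.

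**Step 2. Expanding the resolvent.** By (4.1),
$$
\operatorname{tr}T\delta=\operatorname{tr}_1T_{G\mathsf r}+\operatorname{tr}_0T\delta'+\operatorname{tr}_1T\delta .
$$
The last two terms have norm $O(d^{-9/8})$, so they are negligible when followed by another $\delta$. Inserting this in (4.3) gives
$$
\operatorname{tr}(w-D)^{-1}\approx\operatorname{tr}T+\operatorname{tr}_1T_{G\mathsf r^2}+\operatorname{tr}_0T\delta'T+\operatorname{tr}_1T_{\mathsf r+G\mathsf r^2}\,\delta\,T .
$$
In the last term, we commute $\delta$ to the left by Lemma 4.2(b) and use $\mathsf r^2+G\mathsf r^3=w\mathsf r^3$. In the third term, $\operatorname{tr}_0T=\pi T_{uG\mathsf r}$, and Lemma 2.2(b) gives
$$
(uG\mathsf r)_j=\frac{w}{(w-w_*)^2}\,y_j+O(j^{-5/2}).
$$
The remainder here is negligible by Lemma 4.2(c). Thus
$$
\operatorname{tr}(w-D)^{-1}\approx\operatorname{tr}T+\operatorname{tr}_1T_{G\mathsf r^2}+\frac{w}{(w-w_*)^2}\,\pi T_y\delta'\,T+\operatorname{tr}_1\delta\,T_{w\mathsf r^3}.
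$$

**Step 3. Integrating.** Integrate against $R(w)\,dw/2\pi i$ over $\Gamma$. The first two terms give exactly the operators subtracted in the definition of $\mathcal N$. Hence
$$
\mathcal N\approx\pi T_y\delta'\,T_{\Psi_1(G)}+\operatorname{tr}_1\delta\,T_{\Psi_2(G)},
$$
where
$$
\Psi_1(G)=\frac1{2\pi i}\oint_\Gamma\frac{wR(w)\,dw}{(w-w_*)^2(w-G)},\qquad \Psi_2(G)=\frac1{2\pi i}\oint_\Gamma\frac{wR(w)\,dw}{(w-G)^3}.
$$
Since $K'(w_*)=0$, we have
$$
\Psi_1(w_*)=\Psi_2(w_*)=\tfrac12(wR)''(w_*)=\tfrac12w_*K''(w_*)=w_*/\chi^2 .
$$
By Lemma 2.2(b), both series $-\Psi_i(G)G'/G$ have coefficients $z_j+O(j^{-3/2})$.

Now multiply on the right by $T_{-G'/G}$, whose norm is $O(d^{1/2})$. The errors made so far become $O(d^{-3/4})$. Replacing the two series by $z$ costs $O(d^{-9/8})$. Since $d^{-3/4}\asymp\varepsilon d^{-1/8}$, the proof is complete. ∎

## 5. Proofs of the main theorems

### 5.1 Comparison with the Gaussian ensemble

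Write each nonconstant monomial of $\mathcal P$ as $\xi_kF$, with $k$ its largest index. Define $\mathcal T:\mathcal P\to\mathcal P$ by
$$
\mathcal T1=0,\qquad \mathcal T(\xi_kF)=\mathcal M(c^kF).
$$
Since $\|\xi_kF\|=\varepsilon\|c^kF\|$, we can fix $\Lambda$ so that $\|\mathcal T\|\le\frac12$.

Let $\mathbb E_0$ be the functional that extracts the constant term. Lemma 4.1 and Proposition 4.3 give
$$
\mathbb E=\mathbb E_0+\mathbb E\circ(\mathcal T+\mathcal T'),\qquad\|\mathcal T'\|\le Cd^{-1/8}.
$$
The space $\mathcal P$ is finite-dimensional, so in the dual norm
$$
\|\mathbb E\|\le3,\qquad \|\mathbb E-\mathbb E_0\circ(1-\mathcal T)^{-1}\|\le Cd^{-1/8}.\tag{5.1}
$$

Now pass to the variables $X_k=N\xi_k=P_k-Nm_k$, where $P_k=\sum_jc_j^k$. The weight of $X_k$ is $d^{7/8}v_ke^{\Lambda k/d}$, which does not involve $N$. Written in these variables, the operators $N\delta$, $N\delta'$ and $N\operatorname{tr}_1$ do not involve $N$ or the model either. Moreover,
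$$
\mathcal T(X_kF)=\big(\pi T_{Ny}\,(N\delta')+(N\operatorname{tr}_1)(N\delta)\big)\,T_{z/N}(c^kF).
$$
The series $Ny$ and $z/N$ depend only on $N\chi=\ell^{3/2}$. So, for given $\theta$ and $d$, the operator $\mathcal T$ depends on the model only through $\ell$. Lemma 2.2(b) also gives
$$
Nm_k=Ny_k+O(Nk^{-5/2}).\tag{5.2}
$$

*Proof of Theorem 1.2.* Choose $A>\sum t_i$. We compare the given system with the one having $m=0$, $R_0=\frac12+\frac w{16}$ and $N'=\lfloor\ell^{3/2}/8\rfloor$ particles. This is the Gaussian $\beta$-ensemble with limiting support $[0,1]$. It has a regular edge at $1$, with $\chi=8$.

Use the same $d$ and $\Lambda$ for both systems. Since $8N'=\ell^{3/2}+O(1)$, their operators $\mathcal T$ differ by $O(1/N)$ in norm. For $k_i\asymp\ell$, the monomials in the $X_{k_i}$ that occur have bounded norm. By (5.1) and (5.2), the joint moments of the $P_{k_i}$ are bounded, and they differ between the two systems by $o(1)$. It remains to find their limit in the Gaussian case.

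By [RRV11, Theorem 1.1], in that case $(\ell(c_j-1))_{j\le J}\Rightarrow(\mathfrak a_j)_{j\le J}$ for every $J$. By symmetry, the smallest particle $c_{N'}$ tends to $0$ in probability. For an even $k'\sim k/2$, we have
$$
\sum_{j>J}|c_j|^k\le P_{k'}\max(|c_{J+1}|,|c_{N'}|)^{k-k'} .
$$
Here $P_{k'}$ is tight, and $\mathfrak a_J\to-\infty$ as $J\to\infty$. Hence the $P_{k_i}$ converge jointly in distribution to $\sum_je^{t_i\mathfrak a_j}$. Applying (5.1) with a larger $A$ bounds $\mathbb E\prod_iP_{k_i}^2$. This gives uniform integrability, so the moments converge. ∎

### 5.2 Convergence in distribution

*Proof of Theorem 1.3.* We first discard the negative particles. For even $k$ with $k/\ell\to t>0$,
$$
0\le\sum_{c_j<0}|c_j|^k\le\sum_jc_j^k(1-c_j)^2=P_k-2P_{k+1}+P_{k+2}.
$$
By Theorem 1.2, all moments of the right side tend to zero. So Theorem 1.2 still holds, for even exponents, when the sums are restricted to $c_j>0$.

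Put $\lambda_j=\ell\log c_j$ for these particles, and let $\nu_p^N=\mathbb E\big(\sum_j\delta_{\lambda_j}\big)^{\otimes p}$. The Laplace transforms of $\nu_p^N$ are convex and locally uniformly bounded on $(0,\infty)^p$. By Theorem 1.2, they converge there to the corresponding transforms of the Airy$_\beta$ process.

Let $f\ge0$ be bounded and continuous, with support bounded below. The continuity theorem for Laplace transforms gives
$$
\mathbb E\Big(\sum_jf(\lambda_j)\Big)^p\longrightarrow\mathbf E\Big(\sum_jf(\mathfrak a_j)\Big)^p\qquad\text{for all }p.\tag{5.3}
$$

We check that the limiting moments determine the law. Apply (5.1) and (5.2) with $A=2$ and $k=\lfloor\ell/p\rfloor$. For large $N$, we have $Nm_k\le Cp^{3/2}$ and $d^{7/8}v_k\le Cp^{7/8}$. Expanding $(Nm_k+X_k)^p$ and letting $N\to\infty$ gives
$$
\mathbf E\Big(\sum_je^{\mathfrak a_j/p}\Big)^p\le(Cp^{3/2})^p,
$$
with $C$ independent of $p$. Since $f(\lambda)\le C_fe^{\lambda/p}$ for all $p\ge1$, the right side of (5.3) is at most $(C_f'p^{3/2})^p$. As $\sum_pp^{-3/4}=\infty$, Carleman's criterion for the Stieltjes moment problem applies.

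Therefore $\sum_jf(\lambda_j)\Rightarrow\sum_jf(\mathfrak a_j)$ for every such $f$. This is convergence of point processes on $(-\infty,+\infty]$, and it implies joint convergence of the $J$ largest points. Finally, $\ell(c_j-1)=\lambda_j+o(1)$ for these points. Undoing the normalization $\mathfrak e_N=1$ completes the proof. ∎
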